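\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}
\newtheorem{definition}{Definition}

\newcommand{\DD}{\mathbb{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ddb}{\sqrt{-1}\partial\overline\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Aut}{Aut}

\title[Negatively curved K\"ahler-Einstein covers]{Every projective surface has a K\"ahler-Einstein cover of negative holomorphic sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Very few compact K\"ahler-Einstein manifolds are known to have negative holomorphic sectional curvature. We show that in complex dimension two they dominate everything. Every smooth projective surface has a finite branched cover whose K\"ahler-Einstein metric, normalized by $\Ric=-\omega$, has holomorphic sectional curvature between $-8/7$ and $-1/7$. The same bounds hold for the complete K\"ahler-Einstein metrics on a basis of the Zariski topology of any smooth algebraic surface.

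The covers are branched along fibers of a Lefschetz fibration. We determine, up to a constant factor, how large the branching order must be for the curvature to be negative. The proof identifies the local limits of the metrics as tube domains over convex polygons.
\end{abstract}

\maketitle

\section{Introduction}

The theorem of Aubin and Yau \cite{Aubin,YauRicci} attaches to each compact complex manifold with ample canonical bundle a unique K\"ahler metric with
\begin{equation}\label{KE}
\Ric(\omega)=-\omega .
\end{equation}
By work of Wu-Yau \cite{WuYau} and Tosatti-Yang \cite{TosattiYang}, this applies to every compact K\"ahler manifold whose holomorphic sectional curvature $H$ is negative. However, the solution of \eqref{KE} comes with no information about the sign of its own holomorphic sectional curvature. Khan and Zheng \cite{KhanZheng} asked the following question, which they studied for tube domains. It was raised again for compact manifolds by Broder \cite{Broder}.

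\begin{question}\label{MainQuestion}
Which complex manifolds carry a K\"ahler-Einstein metric with $H<0$?
\end{question}

To our knowledge, the compact examples in the literature are locally symmetric spaces, the branched covers of ball quotients treated by Guenancia and Hamenst\"adt \cite{GH}, and products of these. There are also obstructions. Cheung showed that a compact surface of this kind satisfies $c_2\le 3c_1^2$ (see \cite{Broder}, Theorem 1.6), and Broder and Gaussier \cite{BroderGaussier} found surfaces which violate this inequality although they have Hermitian metrics with $H<0$. Without the Einstein condition, negative curvature is far more flexible \cite{Mohsen}.

In this paper, we show that for surfaces every obstruction disappears on a finite cover.

\begin{theorem}\label{MainTheorem}
Let $X$ be a smooth complex projective surface. There is a smooth projective surface $Y$ with ample canonical bundle and a finite surjective morphism $Y\to X$ such that the K\"ahler-Einstein metric of $Y$ satisfies
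\begin{equation}\label{Pinching}
-\frac87\le H\le-\frac17 .
\end{equation}
Moreover, $X$ is birational to the quotient by a finite group of a compact K\"ahler-Einstein surface satisfying \eqref{Pinching}.
\end{theorem}

There is also a non-compact version. Griffiths \cite{Griffiths} showed that each point of a smooth variety has Zariski neighborhoods which are uniformized by bounded domains and carry complete K\"ahler metrics with $H<0$. For surfaces, we can take this metric to be the canonical one.

\begin{theorem}\label{ZariskiTheorem}
The Zariski topology of a smooth complex algebraic surface has a basis of open sets whose complete K\"ahler-Einstein metrics satisfy \eqref{Pinching}.
\end{theorem}

\subsection{Covers of fibered surfaces}

Theorem \ref{MainTheorem} comes from a nearly complete answer to Question \ref{MainQuestion} for one class of surfaces. By a \emph{Lefschetz fibration} we mean a morphism $f:X\to B$ from a smooth projective surface onto a smooth curve whose fibers are stable curves of genus at least two. We denote its set of critical values by $S_0$.

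\begin{definition}[$(S,m)$-covers]\label{CoverDef}
Let $S\subset B$ be a finite set containing $S_0$ and let $m\ge2$. An $(S,m)$-cover is a finite Galois cover $\pi:Y\to X$, with $Y$ smooth, which is \'etale away from $f^{-1}(S)$ and has the local form
\begin{enumerate}
\item $(\zeta,\tau)\mapsto(\zeta,\tau^m)$ over smooth points of $f^{-1}(S)$, where $f$ is the second coordinate, and
\item $(\xi,\eta)\mapsto(x,y)=(\xi^m,\eta^m)$ over the nodes, where $f=xy$.
\end{enumerate}
\end{definition}

Fix a Riemannian metric on $B$. We let $r(S)$ be the least distance from a point of $S_0$ to a different point of $S$.

\begin{theorem}\label{ThresholdTheorem}
Let $f:X\to B$ be a Lefschetz fibration with $S_0\ne\emptyset$. There are constants $\epsilon>0$ and $A>1$ with the following property. If $S\supset S_0$ is $\epsilon$-dense in $B$ and $Y$ is an $(S,m)$-cover with $m\ge3$, then $K_Y$ is ample, and its K\"ahler-Einstein metric
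\begin{enumerate}
\item satisfies \eqref{Pinching} if $m\ge A\log(1/r(S))$,
\item has $H>0$ somewhere if $m\le A^{-1}\log(1/r(S))$.
\end{enumerate}
\end{theorem}

Since $r(S)$ can be varied continuously, the answer to Question \ref{MainQuestion} depends on more than the deformation type.

\begin{corollary}\label{DeformationCor}
The surface $Y$ in Theorem \ref{MainTheorem} can be chosen to deform to a finite cover $Y'$ of $X$, with ample canonical bundle, whose K\"ahler-Einstein metric has $H>0$ somewhere.
\end{corollary}

When the canonical bundle is ample, the normalized K\"ahler-Ricci flow converges smoothly to the K\"ahler-Einstein metric from any initial metric \cite{Cao,TianZhang}. So every K\"ahler-Ricci flow on $Y$ has $H<0$ for large time, while no flow on $Y'$ does.

\subsection{The role of tube domains}

When $S$ is dense, the hyperbolic metric of the base orbifold is very large, and away from the nodes $Y$ looks like the bidisk. This is an adiabatic limit of the kind studied by Fine \cite{Fine} for smooth fibrations. Near the nodes the metric need not be close to a product. We will see that it is then modeled on a tube domain $T\Omega=\Omega+\sqrt{-1}\mathbb{R}^2$ over a polygon. The K\"ahler-Einstein metrics of these domains are not explicit, so we need the following a priori estimate.

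\begin{proposition}\label{TubeProp}
If $\Omega\subset\mathbb{R}^2$ is a convex domain which contains no line, the complete K\"ahler-Einstein metric of $T\Omega$ satisfies $-9/8\le H\le-1/6$.
\end{proposition}

The proof follows Calabi's method for estimating the cubic form of a Hessian metric \cite{Calabi}, carried one derivative further. It does not use the K\"ahler-Ricci flow. The curvature of certain planar tubes was studied earlier by Gontard \cite{Gontard}. For the geometry of K\"ahler-Einstein metrics in toroidal degenerations we refer to Ruan \cite{Ruan}, and for the sign of $H$ near a smooth divisor at infinity to Schumacher \cite{Schumacher}.

Unlike \cite{GH}, we do not glue an approximate Einstein metric. We bound the volume form from below, up to a constant, and show that such a bound already forces smooth convergence to the model.

\subsection{Limitations}

Theorem \ref{MainTheorem} is false for the Riemannian sectional curvature. Compact K\"ahler surfaces of negative sectional curvature are strongly rigid \cite{SiuRigidity,Zheng}, so there are only countably many of them. Each maps onto only finitely many curves of genus at least two, so none dominates $C\times C$ for a very general such curve $C$. Our argument does not decide the following.

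\begin{question}
Does Theorem \ref{MainTheorem} hold with negative bisectional curvature? Does every projective manifold of dimension at least three have a finite cover whose K\"ahler-Einstein metric has $H<0$?
\end{question}

\section{Background}

\subsection{Conventions}

All K\"ahler-Einstein metrics are normalized by \eqref{KE}. We write $\omega=\sqrt{-1}g_{i\overline j}dz^i\wedge d\overline z^j$, $\Delta=g^{i\overline j}\partial_i\partial_{\overline j}$, and $H(\X)=R(\X,\overline\X,\X,\overline\X)$ for a unit $(1,0)$-vector $\X$. We abbreviate $\sqrt{-1}dw\wedge d\overline w$ to $|dw|^2$. The unit disk $\DD$ has the metric $\omega_\DD=2(1-|w|^2)^{-2}|dw|^2$, for which $H=-1$. On a surface we set $dV=\omega^2/2$, so that \eqref{KE} reads $\ddb\log dV=\omega$.

Every bounded pseudoconvex domain has a unique complete K\"ahler-Einstein metric \cite{ChengYau,MokYau}. This applies to the tubes in Proposition \ref{TubeProp}, which are biholomorphic to such domains.

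\subsection{Analytic preliminaries}

We use the following form of the Cheng-Yau maximum principle.

\begin{lemma}\label{MaxPrinciple}
Let $M$ be a complete K\"ahler-Einstein surface and $R\ge1$. Suppose $F$ is continuous on the closed ball $\overline{B}(p,R)$, and that wherever $F>0$ it is smooth and satisfies $\Delta F\ge cF^2$, with $c>0$. Then $F(p)\le C/(cR)$ for an absolute constant $C$. In particular, if the hypothesis holds on all of $M$, then $F\le0$.
\end{lemma}

\begin{proof}
Let $\psi=R^2-d(p,\cdot)^2$ and consider a positive maximum of $\psi^2F$. By Calabi's trick we may treat $\psi$ as smooth there, and Laplacian comparison gives $\Delta\psi\ge-CR$. At this point
\[
0\ge\Delta\log(\psi^2F)\ge cF-6|\partial\psi|^2/\psi^2+2\Delta\psi/\psi .
\]
Hence $cR^4F(p)\le c\psi^2F\le CR^3$.
\end{proof}

Call a smooth volume form $\nu$ a \emph{subsolution} if $\theta=\ddb\log\nu$ satisfies $\theta\ge0$ and $\theta^2/2\ge\nu$. The volume form of any K\"ahler-Einstein metric, complete or not, is a subsolution. For $v=\log(\nu/dV_M)$, the arithmetic-geometric mean inequality gives $\Delta v\ge2e^{v/2}-2$. Lemma \ref{MaxPrinciple} then yields a local Schwarz lemma:
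\begin{equation}\label{Schwarz}
\nu\le e^{C/R}\,dV_M\ \text{ at $p$, for any subsolution $\nu$ on $\overline B(p,R)$.}
\end{equation}

To pass from volume forms to curvature, we use a special case of Savin's small perturbation theorem, combined with the Schauder estimates. See \cite{Li} for its use in degenerations of Calabi-Yau metrics.

\begin{theorem*}[Savin \cite{Savin}]
Let $\omega$ be a smooth K\"ahler metric on a ball in $\mathbb{C}^2$. Suppose the $v_j$ are smooth, $\omega+\ddb v_j>0$, and $(\omega+\ddb v_j)^2=e^{v_j}\omega^2$. If $v_j\to0$ uniformly, then $v_j\to0$ smoothly on compact subsets.
\end{theorem*}

\subsection{Families of curves}\label{Families}

We treat two settings at the same time.

In the \emph{compact setting}, $f:X\to B$ is a Lefschetz fibration and $\pi:Y\to X$ is an $(S,m)$-cover. We put $\Sigma=\emptyset$. Since $K_X$ is $f$-ample and $K_Y=\pi^*(K_X+(1-\frac1m)f^*S)$, the bundle $K_Y$ is ample once $|S|$ is large, independently of $m$.

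In the \emph{open setting}, $f:X\to B$ is any family of stable pointed curves over a smooth projective curve, with smooth general fiber. The total space may be singular. We let $\Sigma$ be the union of the marked sections and $S_0$ the set of points with singular fiber. For a finite set $S\supset S_0$ we put $m=\infty$ and $Y=X\setminus(\Sigma\cup f^{-1}(S))$, and let $\pi$ be the inclusion. When $|S|\ge3$, the universal cover of $Y$ is a bounded pseudoconvex domain in $\DD\times\mathbb{C}$ with simply connected slices \cite{Griffiths}. So $Y$ has a complete K\"ahler-Einstein metric.

In both settings we assume $|S|$ is large. The orbifold with points of order $m$ at $S$ then has a uniformization $\varpi:\DD\to B$. This map is ramified to order exactly $m$ at each point over $S$ (or omits $S$ if $m=\infty$) and is unramified elsewhere. We define $\omega_B$ by $\varpi^*\omega_B=\omega_\DD$.

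Given $p\in X$, we let $t$ be a coordinate on $B$ centered at $f(p)$ and defined for $|t|\le 1$. If $p$ is a node of its fiber, it has a neighborhood
\[
\{xy=t^k,\ |x|<1,\ |y|<1\},
\]
where $k=1$ in the compact setting. If $p\in\Sigma$, we use coordinates $(x,t)$ with $|x|<1$ and $\Sigma=\{x=0\}$, and we set $y=0$.

Let $\lambda$ be the complete hyperbolic metric on the fibers of $f$ with their nodes and marked points removed. We need two classical facts about it.
\begin{enumerate}
\item[(F1)] $\lambda$ is positive and continuous on the complement of $\Sigma$ and the nodes, including along the singular fibers \cite{Wolpert90,HubbardKoch}.
\item[(F2)] Over $B\setminus S_0$, $\lambda$ is smooth and $\theta_0=\ddb\log\lambda$ is semi-positive on the total space \cite{Wolpert86}. This also follows by applying the log-plurisubharmonicity of the fiberwise Bergman kernel \cite{Berndtsson} to the bounded domain above.
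\end{enumerate}

\begin{lemma}\label{NeckLemma}
In a fixed neighborhood of a node or of a point of $\Sigma$, there is $c>0$ such that, on the smooth fibers,
\begin{equation}\label{Neck}
\lambda\ge c\,\frac{|dx|^2}{|x|^2\log^2\max(|x|,|y|)} .
\end{equation}
\end{lemma}

\begin{proof}
Near a node, the fiber is the annulus $e^{-\ell}<|x|<1$, where $e^{-\ell}=|t|^k$. Its own hyperbolic metric is
\[
\lambda'=\frac{\pi^2\,|dx|^2}{2\ell^2|x|^2\sin^2(\pi\ell^{-1}\log|x|)},
\]
which satisfies \eqref{Neck} with $c=1/2$. The function $v=\log(\lambda/\lambda')$ solves $\ddb v=(e^v-1)\lambda'$, so it has no negative interior minimum. By (F1), it is bounded below on the circles $|x|=1/2$ and $|y|=1/2$, uniformly for small $t$. It is therefore bounded below between them. Near $\Sigma$ we compare with the punctured disk in the same way, using that $v\to0$ at the puncture.
\end{proof}

\section{Planar tube domains have negative holomorphic sectional curvature}

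In this section, we prove Proposition \ref{TubeProp}.

\subsection{The structure equations}

By uniqueness, the metric on $T\Omega$ is invariant under imaginary translations. So $u=\log\det(g_{i\overline j})$ is a function of $x=z+\overline z$, and
\[
g_{i\overline j}=u_{ij},\qquad \det(u_{ij})=e^u .
\]
We regard $g=(u_{ij})$ as a Riemannian metric on the base, with Levi-Civita connection $\nabla$ and cubic form $C=(u_{ijk})$. The Christoffel symbols are $\frac12g^{kl}C_{ijl}$. In an orthonormal frame, we have the standard identities (see \cite{Calabi,Shima})
\begin{gather}
\nabla_lC_{ijk}=u_{ijkl}-\tfrac12(C_{ijp}C_{klp}+C_{ikp}C_{jlp}+C_{ilp}C_{jkp}),\label{NablaC}\\
K=\tfrac14(C_{12p}C_{12p}-C_{11p}C_{22p}),\quad C_{ppi}=u_i,\quad \nabla_i\nabla_ju=g_{ij}-\tfrac12C_{ijp}u_p.\label{Standard}
\end{gather}
Here $K$ is the Gauss curvature. Note that $\nabla C$ is totally symmetric.

Let $Z=e_1-\sqrt{-1}e_2$, where $e_1,e_2$ is an oriented orthonormal frame. A component of a tensor has \emph{weight} $s$ if the number of its arguments equal to $Z$ exceeds the number equal to $\overline Z$ by $s$. We write $D$ and $\overline D$ for covariant differentiation of such components along $Z$ and $\overline Z$. In weight $s$, the Ricci identity is $\overline DD-D\overline D=2sK$. We define
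\begin{gather*}
\alpha=\tfrac14C(Z,Z,Z),\qquad \beta=\tfrac14C(Z,Z,\overline Z)=\tfrac14Du,\qquad q=D\alpha,\\
a=|\alpha|^2,\qquad b=|\beta|^2,\qquad \gamma=\beta^2+\alpha\overline\beta .
\end{gather*}
The functions $a$, $b$, $|q|$ and $|\gamma|$ do not depend on the frame. Since $\nabla u=2(\overline\beta Z+\beta\overline Z)$, the identities \eqref{Standard} and the symmetry of $\nabla C$ give
\begin{equation}\label{Structure}
\overline D\beta=\tfrac12-2b,\qquad D\beta=\overline D\alpha=-\gamma,\qquad K=\tfrac12(a-b).
\end{equation}
On invariant functions, the Laplacian $\Delta$ of $T\Omega$ is
\[
L=\Delta_g+\tfrac12\nabla_{\nabla u}=\tfrac12(D\overline D+\overline DD)+\overline\beta D+\beta\overline D,
\]
and we let $L$ act on tensors by the same formula. The next lemma is verified in the appendix.

\begin{lemma}\label{Identities}
We have
\begin{align}
Lb&=2|\gamma|^2+8(b-\tfrac14)(b-\tfrac18),\label{Lb}\\
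La&=|q|^2+|2\gamma-\beta^2|^2+3a(a-\tfrac13),\label{La}\\
Lq&=(8a-1)q-4\gamma^2.\label{Lq}
\end{align}
Furthermore, for each unit $(1,0)$-vector $\X$ there is $\kappa\in\mathbb{C}$ with $|\kappa|\le1$ such that
\begin{equation}\label{Hformula}
-H(\X)=(1-|\kappa|^2)\left(\tfrac12+b-a\right)+|\kappa|^2\left(\tfrac34+\tfrac{a-b}2\right)+\tfrac12\re\left((q+2\alpha\beta)\kappa^2\right).
\end{equation}
\end{lemma}

\subsection{Proof of Proposition \ref{TubeProp}}

By \eqref{Lb} and \eqref{La}, Lemma \ref{MaxPrinciple} applies to $b-\frac14$ and to $a-\frac13$. Hence
\[
b\le\tfrac14,\qquad a\le\tfrac13 .
\]
Now consider $F=|q|+2a$. Where $F>3/4$ we have $q\ne0$, so $F$ is smooth. By \eqref{Lq} and Kato's inequality,
\[
L|q|\ge(8a-1)|q|-4|\gamma|^2\ge(8a-1)|q|-2|2\gamma-\beta^2|^2-2b^2 .
\]
Adding twice \eqref{La}, we find
\[
LF\ge2F^2-F-2a^2-2b^2\ge2F^2-F-\tfrac38\ge2\left(F-\tfrac34\right)^2 .
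\]
A further application of Lemma \ref{MaxPrinciple} gives $|q|\le\frac34-2a$.

By \eqref{Hformula}, $-H(\X)$ is a convex combination of two numbers. The first is $\frac12+b-a\in[\frac16,\frac34]$. The second differs from $\frac34+\frac{a-b}2$ by at most $\frac38-a+\sqrt{ab}$. So it is at most $\frac98-\frac12(\sqrt a-\sqrt b)^2\le\frac98$, and at least
\[
\tfrac38+\tfrac32a-\tfrac12b-\sqrt{ab}\ \ge\ \tfrac38-\tfrac23b\ \ge\ \tfrac5{24}.
\]
This proves the proposition. \qed

\section{Control of the curvature by the volume form}

\subsection{Convergence to a model}

By a \emph{model} we mean a complex surface $M$ biholomorphic to $T\Omega$, where $\Omega$ is a finite intersection of open half-planes and contains no line. For instance, the bidisk is the tube over a quadrant. We say that open sets $M_j$ \emph{exhaust} $M$ if each compact subset lies in $M_j$ for all large $j$.

\begin{lemma}\label{Localization}
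Let $M$ be a model with complete K\"ahler-Einstein metric $\omega_M$. Let $\omega_j$ be K\"ahler-Einstein metrics, not necessarily complete, on open sets exhausting $M$. Suppose there are $c>0$ and a compact set $K_0$ such that, on each compact subset of $M\setminus K_0$, we have $dV_j\ge c\,dV_M$ for all large $j$. Then $\omega_j\to\omega_M$ smoothly on compact sets.
\end{lemma}

\begin{proof}
Let $v_j=\log(dV_j/dV_M)$, so that $\omega_j=\omega_M+\ddb v_j$. By Savin's theorem, it suffices to show that $v_j\to0$ locally uniformly. The upper bound follows from \eqref{Schwarz}.

Each half-plane defining $\Omega$ gives, after a Cayley transform, a holomorphic map $\phi_i:M\to\DD$. Together these map $M$ properly into a polydisk. By Yau's Schwarz lemma \cite{YauSchwarz}, $\phi_i^*\omega_\DD\le\omega_M$. So a small multiple $\rho$ of $-\sum_i\log(1-|\phi_i|^2)$ is a proper non-negative function with $\ddb\rho\le\omega_M$.

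Fix $\delta\in(0,1)$, and choose $T$ with $K_0\subset\{\rho<T\}$ and $\delta T+\log c\ge0$. For large $j$, consider the minimum of $v_j+\delta\rho$ on $\{\rho\le T\}$. If it is attained where $\rho=T$, it is non-negative. Otherwise $\omega_j\ge(1-\delta)\omega_M$ at the minimum point, so $v_j\ge2\log(1-\delta)$ there. In either case
\[
v_j\ge2\log(1-\delta)-\delta\rho\quad\text{on }\{\rho\le T\}.
\]
Since $\delta$ can be taken small and $T$ large, the lower bound follows.
\end{proof}

\subsection{A global lower bound}

We return to the two settings of Subsection \ref{Families}. The K\"ahler-Einstein metric $\omega$ of $Y$ is invariant under the Galois group. So in both settings we may view it as a metric on $U=X\setminus(\Sigma\cup f^{-1}(S))$.

\begin{lemma}\label{LowerBound}
On $U$ we have $dV\ge\nu:=\lambda\wedge f^*\omega_B$.
\end{lemma}

\begin{proof}
We have $\ddb\log\nu=\theta_0+f^*\omega_B$. By (F2), $\theta_0$ is semi-positive, and it restricts to $\lambda$ on the fibers. Hence
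\begin{equation}\label{Subsolution}
\tfrac12(\theta_0+sf^*\omega_B)^2\ge s\nu\qquad\text{for }s>0 .
\end{equation}
In the open setting, $\nu$ is a subsolution on the complete manifold $U$, and we conclude by \eqref{Schwarz}.

In the compact setting, the ratio $\nu/dV$ is bounded. Away from the nodes this follows from (F1), since $\omega_B$ is smooth in the variable $t^{1/m}$. Near a node we have $\lambda\le\lambda'\le C|d\xi|^2/|\xi|^2$ and $f^*\omega_B\le C|d(\xi\eta)|^2$, so $\nu\le C|d\xi|^2\wedge|d\eta|^2$.

Let $\chi\le0$ be a smooth function on $B\setminus S$ which tends to $-\infty$ at $S$ and satisfies $\ddb\chi\ge-\omega_B$. A small multiple of the logarithm of the norm of a section defining $S$ will do. For $\delta\in(0,1)$, the function $\log(\nu/dV)+\delta\chi\circ f$ attains its maximum in $U$. At that point $\theta_0+(1-\delta)f^*\omega_B\le\omega$, so $(1-\delta)\nu\le dV$ by \eqref{Subsolution}. The maximum is therefore at most $-\log(1-\delta)$. We now let $\delta\to0$.
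\end{proof}

\section{The K\"ahler-Einstein metrics of fibered surfaces}

In this section, we prove Theorem \ref{ThresholdTheorem}. Part (1) is proved together with its analogue in the open setting.

\begin{proposition}\label{OpenProp}
In the open setting, there is $\epsilon>0$ such that the K\"ahler-Einstein metric of $Y$ satisfies \eqref{Pinching} whenever $S$ is $\epsilon$-dense.
\end{proposition}

\subsection{The base becomes large}

We will use the following consequence of Hurwitz's theorem twice.
\begin{enumerate}
\item[$(*)$] Suppose that holomorphic maps $h_j$ between Riemann surfaces converge locally uniformly to $h$, and that $h'(w)\ne0$. Then $h(w)$ is not a limit of points $s_j$ such that every point of $h_j^{-1}(s_j)$ is critical for $h_j$.
\end{enumerate}

\begin{lemma}\label{BaseLemma}
Let $S_j$ be $\epsilon_j$-dense with $\epsilon_j\to0$, let $2\le m_j\le\infty$, and let $\varpi_j$ be any corresponding uniformizations. Then $d\varpi_j\to0$ locally uniformly on $\DD$.
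\end{lemma}

\begin{proof}
Otherwise a subsequence converges to a non-constant map, either directly or after rescaling by Zalcman's lemma. Every point of $B$ is a limit of points of $S_j$, which contradicts $(*)$.
\end{proof}

\subsection{Reduction to charts}

Suppose that Theorem \ref{ThresholdTheorem}(1) or Proposition \ref{OpenProp} fails. We then have $1/j$-dense sets $S_j$, and surfaces $Y_j$ whose metrics $\omega_j$ violate \eqref{Pinching}. In the compact setting $r(S_j)\to0$ and
\begin{equation}\label{LargeOrder}
m_j/\log(1/r(S_j))\to\infty .
\end{equation}
The failure of \eqref{Pinching} is an open condition, so we may assume it occurs at a point $p_j\in U_j$. We will pass to subsequences freely. In particular, $p_j\to p\in X$. We normalize $\varpi_j(0)=f(p_j)$. By Lemma \ref{BaseLemma}, the functions $t_j=t\circ\varpi_j$ are defined on disks exhausting $\DD$, have modulus less than one there, and tend to zero locally uniformly.

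By a \emph{chart} for $Y_j$ we mean a holomorphic map $\Phi$ from a complex surface to $X$ which is locally the composition of $\pi$ with a biholomorphism onto an open subset of $Y_j$. It need not be injective. The pullback $\Phi^*\omega_j$ is a smooth K\"ahler-Einstein metric.

We will find a model $M$ and charts $\Phi_j$, on open sets exhausting $M$, with two properties.
\begin{enumerate}
\item[(a)] Each $p_j$ is the image of a point in a fixed compact subset of $M$.
\item[(b)] There are $c>0$ and a compact set $K_0$ such that, on each compact subset of $M\setminus K_0$ and for large $j$, we have $\Phi_j^*\nu_j\ge c\,dV_M$ at the points lying over $U_j$.
\end{enumerate}
Lemmas \ref{LowerBound} and \ref{Localization} then give $\Phi_j^*\omega_j\to\omega_M$ smoothly. Since $[-9/8,-1/6]\subset(-8/7,-1/7)$, this contradicts Proposition \ref{TubeProp}.

\subsection{Smooth points of the fibers}\label{SmoothCase}

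Suppose first that $p$ is neither a node nor a point of $\Sigma$. Remove the nodes and marked points from its fiber, and let $F$ be the component containing $p$. The universal cover $\DD$ of $F$ is a closed submanifold of the universal cover of a tubular neighborhood of $F$. By Siu's theorem \cite{SiuStein}, it has a Stein neighborhood, to which its coordinate $\zeta$ extends holomorphically. The map $(\zeta,t)$ is biholomorphic near $\DD$. Inverting it, we get a local biholomorphism $\sigma$ from a neighborhood of $\DD\times\{0\}$ in $\DD\times\mathbb{C}$ to $X$. It preserves $t$, and $\sigma(\cdot,0)$ is the universal covering of $F$.

Take $M=\DD^2$ and
\[
\Phi_j(\zeta,w)=\sigma(\zeta,t_j(w)).
\]
These are charts, because $\varpi_j$ and $\pi$ ramify to the same order over $S_j$. Property (a) is clear. By (F1), $\Phi_j^*\nu_j\to\omega_\DD(\zeta)\wedge\omega_\DD(w)=dV_M$, which gives (b).

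Next, suppose $p\in\Sigma$. Let $x_j=x(p_j)$ and $s_j=-\log|x_j|\to\infty$. Take $M=\{\re\zeta>0\}\times\DD$, and define $\Phi_j$ by
\begin{equation}\label{LogChart}
x=x_je^{-s_j(\zeta-1)},\qquad t=t_j(w).
\end{equation}
Then $\Phi_j(1,0)=p_j$, and (b) follows from \eqref{Neck}.

\subsection{Nodes, far from the singular fiber}

Now let $p$ be a node. By symmetry, we may assume $|x(p_j)|\ge|y(p_j)|$. In this subsection we suppose that $t_j$ has no zeros on a sequence of disks exhausting $\DD$. This always holds in the open setting. Let $\ell_j=-k\log|t_j(0)|\to\infty$, and write
\[
t_j=\psi_j\circ h_j,\qquad \psi_j(z)=t_j(0)e^{-\ell_j(z-1)/k},\qquad h_j(0)=1 .
\]
Since $\re h_j>0$, the $h_j$ converge to a holomorphic function $h$ on $\DD$ with $h(0)=1$ and $\re h>0$. The next lemma is the reason that tube domains appear.

\begin{lemma}\label{StripLemma}
Either $h$ is constant, or it maps $\DD$ biholomorphically onto $\{\re z\in I\}$ for an open interval $I\subset(0,\infty)$.
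\end{lemma}

\begin{proof}
Suppose $h$ is not constant. Let
\[
E_j=\{-k\ell_j^{-1}\log|t(s)|\ :\ s\in S_j,\ 0<|t(s)|<1\}.
\]
We may assume that these sets converge, in the sense of Kuratowski, to a closed subset $E$ of $(0,\infty)$. For each $e\in E_j$, the set $\psi_j^{-1}(S_j)$ contains an arithmetic progression of step $2\pi k/\ell_j$ along the line $\re z=e$. All preimages of these points under $h_j$ are critical. The step tends to zero, so by $(*)$ every point of $h^{-1}(\{\re z\in E\})$ is critical for $h$. As $h$ is an open map with isolated critical points, this set is empty. Therefore $1\notin E$, and $h$ maps into $P=\{\re z\in I\}$, where $I$ is the component of $(0,\infty)\setminus E$ containing $1$.

Conversely, $\psi_j$ omits $S_j$ on a sequence of convex sets exhausting $P$. On these sets it lifts through $\varpi_j$ to a map $\widetilde\psi_j$ into $\DD$ with $\widetilde\psi_j(1)=0$. Since $\varpi_j$ is injective near $0$, the map $\widetilde\psi_j\circ h_j$ is the identity near $0$. In the limit we obtain $\widetilde\psi:P\to\DD$ with $\widetilde\psi(1)=0$ and $\widetilde\psi'(1)h'(0)=1$. By the Schwarz lemma, $\widetilde\psi$ and $h$ are mutually inverse.
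\end{proof}

With $x_j$ and $s_j$ as before, let $\Lambda=\lim\ell_j/s_j\in[2,\infty]$, and set
\[
M=\{(\zeta,w)\in\mathbb{C}\times\DD\ :\ 0<\re\zeta<\Lambda\re h(w)\}.
\]
If $\Lambda=\infty$ or $h$ is constant, $M$ is a bidisk. Otherwise, Lemma \ref{StripLemma} shows that $(\zeta,h(w))$ identifies $M$ with the tube over the polygon
\[
\{(x_1,x_2)\ :\ x_2\in I,\ 0<x_1<\Lambda x_2\}.
\]
So $M$ is a model in every case. Define $\Phi_j$ by \eqref{LogChart} and $y=t^k/x$. Then $\Phi_j(1,0)=p_j$, and
\[
-s_j^{-1}\log|x|=\re\zeta,\qquad -s_j^{-1}\log|y|\to\Lambda\re h(w)-\re\zeta .
\]
Let $d(\zeta,w)$ be the smaller of the two right-hand sides. Both $x$ and $y$ tend to zero on compact subsets of $M$, so the $\Phi_j$ are charts on sets exhausting $M$. By \eqref{Neck}, on each compact set and for large $j$,
\[
\Phi_j^*\nu_j\ge\tfrac c2\,d^{-2}\,|d\zeta|^2\wedge\omega_\DD(w).
\]

To obtain (b), it remains to check that $dV_M\le Cd^{-2}|d\zeta|^2\wedge\omega_\DD(w)$ at each point $(\zeta_0,w_0)$. When $\Lambda<\infty$, the automorphism $\zeta\mapsto\Lambda h(w)-\zeta$ preserves both sides, so we may assume $d=\re\zeta_0$. By Harnack's inequality, $\re h\ge\frac34\re h(w_0)$ on a hyperbolic disk $V$ of fixed radius about $w_0$. Hence $M$ contains the bidisk $\{|\zeta-\zeta_0|<d/2\}\times V$. Applying \eqref{Schwarz} on this bidisk gives the bound.

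\subsection{Nodes, near the singular fiber}

In the remaining case, we are in the compact setting and each $t_j$ has a zero in a fixed compact subset of $\DD$. We recenter the uniformizations so that $t_j(0)=0$. Then $f(p_j)=\varpi_j(w_j)$, with $w_j$ in a fixed compact set.

All zeros of $t_j$ have order $m_j$. So $t_j=\tau_j^{m_j}$ on disks exhausting $\DD$, with $|\tau_j|<1$. Let $\rho_j^{m_j}$ be the least non-zero value of $|t|$ on $S_j$. It is at least a fixed multiple of $r(S_j)$, so $\rho_j\to1$ by \eqref{LargeOrder}. The map $\tau\mapsto\tau^{m_j}$ on $\{|\tau|<\rho_j\}$ lifts through $\varpi_j$ to a map into $\DD$ which inverts $\tau_j$ near $0$. The Schwarz lemma gives $|\tau_j'(0)|\ge\rho_j$, so $\tau_j$ converges to a rotation. In other words, in the variable $\tau=t^{1/m_j}$,
\begin{equation}\label{BaseLimit}
\omega_B\to\omega_\DD(\tau)\quad\text{locally uniformly on }\DD,
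\end{equation}
and $|\tau(p_j)|$ is bounded away from $1$.

Write $p_j=(\xi_j^{m_j},\eta_j^{m_j})$. Since $|\eta_j|^2\le|\xi_j\eta_j|=|\tau(p_j)|$, the points $\eta_j$ stay in a compact subset of $\DD$. If the $\xi_j$ do too, let $g_j$ be the identity. If $|\xi_j|\to1$, let $g_j$ be an automorphism of $\DD$ with $g_j(0)=\xi_j$. Take $M=\DD^2$, and define $\Phi_j(\zeta,\eta)$ by
\[
\xi=g_j(\zeta),\qquad (x,y)=(\xi^{m_j},\eta^{m_j}).
\]
This is a chart on $\DD\times\{|\eta|<\rho_j\}$, and (a) holds. Both $x$ and $y$ tend to zero locally uniformly. When $|\xi_j|\to1$, this follows for $x$ from Hurwitz's theorem, because $x(p_j)\to0$ and the zero of $g_j$ leaves every compact set.

Let $\mu=\max(|\xi|,|\eta|)$ and $\mu'=\min(|\xi|,|\eta|)$. By \eqref{Neck} and \eqref{BaseLimit}, with $\tau=\xi\eta$, we have on compact sets and for large $j$
\[
\Phi_j^*\nu_j\ge c\,\frac{|d\xi|^2\wedge|d\eta|^2}{(\log\mu)^2(1-|\xi\eta|^2)^2}.
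\]
We always have $1-|\xi\eta|^2\le2(1-\mu'^2)$. If $\mu\ge1/2$, we also have $|\log\mu|\le C(1-\mu^2)$. So $\Phi_j^*\nu_j\ge c'\,dV_M$ wherever $\mu\ge1/2$. If $g_j$ is the identity, this is (b) with $K_0=\{\mu\le1/2\}$. Otherwise $|g_j|\to1$ locally uniformly, and (b) holds with $K_0=\emptyset$.

This completes the proof of Theorem \ref{ThresholdTheorem}(1) and Proposition \ref{OpenProp}. \qed

\subsection{Small branching order forces positive curvature}

We now prove Theorem \ref{ThresholdTheorem}(2). Suppose that $H\le0$ on $Y$. We must show that $\log(1/r(S))\le Cm$. We do so by estimating the volume form over a node in two ways.

Choose a node $p$ such that $r(S)$ is attained at $f(p)$, and normalize $\varpi(0)=f(p)$. Two rotations of order $m\ge3$ with distinct centers never generate an elementary Fuchsian group. So by the Margulis lemma, the points of $\varpi^{-1}(S)$ are separated by an absolute hyperbolic distance. It follows that there is an absolute constant $\rho\in(0,1)$ such that, on $\{|w|<\rho\}$, the map $\varpi$ meets $S$ only at $0$ and identifies only points with the same $m$-th power. If $\epsilon$ is small, Lemma \ref{BaseLemma} shows that this disk maps into $\{|t|<1\}$. Thus $t\circ\varpi=\tau^m$ with $\tau$ univalent.

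By Koebe's theorem, the image of $\tau$ contains the disk of radius $\delta=\rho|\tau'(0)|/4\le1/4$. No point of $S$ has $0<|t|<\delta^m$, so
\begin{equation}\label{DeltaBound}
\delta^m\le Cr(S).
\end{equation}
Moreover, $(\xi,\eta)\mapsto(\xi^m,\eta^m)$ is a chart on $N=\{(\xi,\eta)\in\DD^2:|\xi\eta|<\delta\}$. Let $G=\det(g_{i\overline j})$ in these coordinates.

For the lower bound on $G$, recall that the average of $H$ over the unit sphere is $-2/3$. A polynomial of bounded degree and constant sign on the sphere is controlled by its average, and $H$ determines the curvature tensor. So the curvature of $Y$ is bounded by an absolute constant (compare the quantitative Berger lemma in \cite{KhanZheng}). As the metric is Einstein, its pullback by the exponential map has uniformly bounded geometry on a ball of fixed radius.

The map $f\circ\pi$ lifts through $\varpi$ to a holomorphic function $w$ from the universal cover of $Y$ to $\DD$. Interior estimates for harmonic functions give $|\nabla\partial w|\le C$. We can choose the lift so that $w=\xi\eta/\tau'(0)+O(|\xi\eta|^2)$ near a point over $p$. In a unitary frame at this point, the determinant of $\nabla\partial w$ has modulus $|\tau'(0)|^{-2}G(0)^{-1}$. Therefore
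\begin{equation}\label{GLower}
G(0)\ge c\,\delta^{-2}.
\end{equation}

For the upper bound, let $|\xi_0|=\sqrt\delta$. The map $(\zeta,z)\mapsto(\xi_0e^\zeta,\ \xi_0^{-1}e^{-\zeta}z)$ has Jacobian one, and sends the bidisk $\{|\zeta|<\frac14\log(1/\delta),\ |z|<\delta\}$ into $N$. We apply \eqref{Schwarz} on this bidisk, at the points with $\zeta=0$ and $|z|=\delta/2$. This gives
\[
G\le C\delta^{-2}(\log\delta)^{-2}\quad\text{on the torus }\{|\xi|=\sqrt\delta,\ |\eta|=\sqrt\delta/2\}.
\]
Since $\log G$ is plurisubharmonic on $N$, the same bound holds at the origin. Comparing with \eqref{GLower}, we get $\log(1/\delta)\le C$. By \eqref{DeltaBound}, $\log(1/r(S))\le Cm$. \qed

\section{Geometric consequences}

\subsection{Existence of the covers}

\begin{lemma}\label{CoversExist}
Let $f:X\to B$ be a Lefschetz fibration with irreducible fibers which has a section. Then an $(S,m)$-cover exists for every $m\ge2$ and every finite $S\supset S_0$ with $|S|\ge5$.
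\end{lemma}

\begin{proof}
Let $F$ be a smooth fiber and $W=H_1(F,\mathbb{Z}/m)$. By Selberg's lemma, the Fuchsian group of the base orbifold has a finite quotient $Q$ in which the loop around each point of $S$ has order exactly $m$. The section gives a homomorphism
\[
\varphi:\pi_1(U)=\pi_1(F)\rtimes\pi_1(B\setminus S)\longrightarrow(W\rtimes\Aut W)\times Q .
\]
The smooth part of each fiber is connected, so any meridian of $f^{-1}(s)$ is conjugate to one lying in the section. By the Picard-Lefschetz formula, the monodromy $T$ around $s$ satisfies $(T-1)^2=0$, so $T^m=1$ on $W$. Thus $\varphi$ sends each meridian to an element of order exactly $m$.

At a node, the local fundamental group is $\mathbb{Z}^2$, generated by two meridians $\mu_1,\mu_2$, and $\mu_1\mu_2^{-1}$ is the vanishing cycle. Suppose $\varphi(\mu_1^i\mu_2^j)=1$. Projecting to $Q$ shows that $m$ divides $i+j$, so $\varphi$ kills the $i$-th power of the vanishing cycle. This cycle is non-separating, so it is primitive in homology. Hence $m$ divides $i$, and the local kernel is exactly $m\mathbb{Z}^2$.

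The normalization of $X$ in the cover of $U$ defined by $\ker\varphi$ therefore has the local forms of Definition \ref{CoverDef}. In particular, it is smooth.
\end{proof}

\subsection{Proof of Theorem \ref{MainTheorem} and Corollary \ref{DeformationCor}}

Embed $X$ by a high power of an ample bundle, so that a smooth hyperplane section $F$ has genus at least two and $b_1(F)>b_1(X)$. We use the following facts from Lefschetz theory (\cite{Voisin}, Chapters 2 and 3). The singular sections form an irreducible hypersurface $X^\vee$ of the dual projective space. Outside a subset of codimension two, each of them has a single node. The vanishing cycles are conjugate up to sign, and they span the kernel of $H_1(F,\mathbb{Q})\to H_1(X,\mathbb{Q})$. This kernel is non-zero, so the vanishing cycles are non-separating and these nodal sections are irreducible.

Blowing up the base points of a general pencil gives a Lefschetz fibration $\widehat X\to\mathbb{P}^1$ with irreducible fibers and a section. Choose $S$ dense and then $m$ large. By Lemma \ref{CoversExist} and Theorem \ref{ThresholdTheorem}(1), $\widehat X$ has a Galois cover satisfying \eqref{Pinching}. This proves the birational statement.

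To get a finite morphism, we replace the pencil by a general conic $B_1$ in the dual space. It meets $X^\vee$ transversally at general points. So
\[
X_1=\{(x,b)\in X\times B_1\ :\ x\text{ lies on the hyperplane }b\}
\]
is smooth, and $X_1\to B_1$ is a Lefschetz fibration with irreducible fibers. The plane of $B_1$ is a net without base points, so $X_1\to X$ is finite of degree two. Now let $B_2\subset X_1$ be a smooth ample curve which meets the singular fibers transversally at smooth points. Then $B_2\to B_1$ is \'etale over the critical values. Therefore $X_2=X_1\times_{B_1}B_2$ is smooth and finite over $X$, and $X_2\to B_2$ is a Lefschetz fibration with irreducible fibers and a tautological section. We take $Y$ to be an $(S,m)$-cover of $X_2$ with $S$ dense and $m$ large. This proves Theorem \ref{MainTheorem}.

For the corollary, take $S=S'\cup\{s\}$, where $S'\supset S_0$ is already $\epsilon$-dense and $s\notin S'$. Keeping $m$ fixed, move $s$ within $B_2\setminus S'$ towards a point of $S_0$. The branch divisor moves by an isotopy, so the covers form a smooth family. Since $r(S)\to0$, Theorem \ref{ThresholdTheorem}(2) eventually applies. \qed

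\subsection{Proof of Theorem \ref{ZariskiTheorem}}

Fix a point $p$ and a Zariski neighborhood of it. By Artin's theorem on elementary fibrations (\cite{SGA4}, Expos\'e XI, Proposition 3.3), there is a smaller neighborhood of the form $\overline V\setminus\Sigma$. Here $f:\overline V\to B^\circ$ is a smooth projective family of connected curves over a smooth curve, and $\Sigma\to B^\circ$ is finite \'etale. After enlarging $\Sigma$ by a general hypersurface section and shrinking $B^\circ$ around $f(p)$, we may assume that $\Sigma$ has degree at least three.

Pass to a connected finite \'etale cover of $B^\circ$ which splits $\Sigma$ and carries a level three structure. By the stable reduction theorem \cite{DM,Knudsen}, the family extends to a family of stable pointed curves over the completion $B'$ of this cover. Let $S\subset B^\circ\setminus\{f(p)\}$ be finite. Let $S'\subset B'$ consist of the preimage of $S$ and the points at infinity. We can make $S'$ as dense as we like by choosing $S$ suitably. By Proposition \ref{OpenProp}, a finite \'etale cover of the neighborhood $\overline V\setminus(\Sigma\cup f^{-1}(S))$ of $p$ then satisfies \eqref{Pinching}. Hence so does the neighborhood itself. \qed

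\section{Examples}

\subsection{Kodaira fibrations}
If $f:X\to B$ has no singular fibers, only the first case of Subsection \ref{SmoothCase} occurs, and it works for any $m\ge2$. Pull $X$ back to a double cover of $B$ branched along an $\epsilon$-dense set. As $\epsilon\to0$, the infimum and supremum of $H$ for the K\"ahler-Einstein metric tend to $-1$ and $-1/2$, which are the values for the bidisk.

\subsection{A pencil of conics}
The conics through four general points of $\mathbb{P}^2$ form a family of stable four-pointed curves. By Proposition \ref{OpenProp}, if we remove from $\mathbb{P}^2$ the three singular conics and a sufficiently dense finite set of the others, the complete K\"ahler-Einstein metric of the complement satisfies \eqref{Pinching}.

\appendix
\section{Verification of Lemma \ref{Identities}}

\subsection{The Bochner formulas}
By \eqref{Structure} and the Ricci identity, in weight $s$ we have
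\begin{equation}\label{Factor}
L=(D+\beta)(\overline D+\overline\beta)+\tfrac s2(a-b)+b-\tfrac12 .
\end{equation}
The structure equations also give
\begin{gather*}
Da=\overline\alpha q-\alpha\overline\gamma,\qquad Db=(\tfrac12-2b)\beta-\overline\beta\gamma,\\
D\gamma=-2\beta\gamma+\overline\beta q+(\tfrac12-2b)\alpha,\qquad \overline Dq=-D\gamma+3(a-b)\alpha .
\end{gather*}
It follows that
\[
(\overline D+\overline\beta)\beta=\tfrac12-b,\quad(\overline D+\overline\beta)\alpha=-\beta^2,\quad(\overline D+\overline\beta)q=2\beta^3+(3a+b-\tfrac12)\alpha .
\]
Using \eqref{Factor} with $s=1$ and $s=3$, we find
\[
L\beta=\alpha\overline\beta^2+\tfrac12(a+5b-1)\beta,\qquad L\alpha=\beta^3+\tfrac12(3a+3b-1)\alpha .
\]
Equations \eqref{Lb} and \eqref{La} now follow from $L|\phi|^2=2\re(\overline\phi L\phi)+|D\phi|^2+|\overline D\phi|^2$, together with
\[
|\gamma|^2=b^2+ab+2\re(\alpha\overline\beta^3),\qquad|2\gamma-\beta^2|^2=b^2+4ab+4\re(\alpha\overline\beta^3).
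\]
Finally, \eqref{Factor} with $s=4$ gives
\begin{align*}
Lq&=-6\beta^2\gamma+2\beta^4+(3a+b-\tfrac12)(q+\alpha\beta)+\alpha(3Da+Db)+(2a-b-\tfrac12)q\\
&=(8a-1)q-4(\beta^4+2b\alpha\beta+\alpha^2\overline\beta^2),
\end{align*}
which is \eqref{Lq}.

\subsection{The holomorphic sectional curvature}
The curvature of the tube is $R_{i\overline jk\overline l}=-u_{ijkl}+C_{ikp}C_{jlp}$. We identify $(1,0)$-vectors with complex tangent vectors of the base. By \eqref{NablaC},
\[
-H(\X)=\nabla C(\X,\overline\X,\X,\overline\X)+|C(\X,\overline\X,\cdot)|^2-\tfrac12|C(\X,\X,\cdot)|^2 .
\]
Write $\X=(\xi Z+\eta\overline Z)/\sqrt2$ with $|\xi|^2+|\eta|^2=1$, and let $\kappa=2\xi\overline\eta$. Then $\det(\X,\overline\X)^2=|\kappa|^2-1$, so the formula for $K$ gives
\[
|C(\X,\X,\cdot)|^2=|C(\X,\overline\X,\cdot)|^2+2(a-b)(1-|\kappa|^2).
\]
The symmetric product of $\X$ and $\overline\X$ is $\frac14(\kappa Z^2+2Z\overline Z+\overline\kappa\overline Z^2)$. Therefore
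\begin{align*}
\nabla C(\X,\overline\X,\X,\overline\X)&=\tfrac12\re(q\kappa^2)-2\re(\gamma\kappa)+(1+\tfrac12|\kappa|^2)(\tfrac12-2b),\\
|C(\X,\overline\X,\cdot)|^2&=|\kappa\alpha+2\beta+\overline{\kappa}\overline{\beta}|^2\\
&=|\kappa|^2(a+b)+4b+4\re(\gamma\kappa)+2\re(\alpha\beta\kappa^2).
\end{align*}
Substituting these into the expression for $-H(\X)$ gives \eqref{Hformula}.

\end{document}
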